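\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cT}{{\cal T}}
\newcommand{\bt}{{\bf t}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\finproof}{{\hfill\rule{5pt}{5pt}}\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\begin{center}
{\Large\bf The deformed Virasoro algebra from\\[2mm] corner transfer matrices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the deformed Virasoro algebra is the symmetry algebra of the
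Andrews--Baxter--Forrester model, for any number $r-1\ge3$ of heights and at
every temperature of regime III. The thermodynamic limit on the torus exists
and splits into $2r-4$ gapped pure phases. In each of them the density matrix
of a half-line is given by Baxter's corner transfer matrix, whose generator $D$
has the spectrum of a unitary minimal model. This establishes the
Andrews--Baxter--Forrester formula for the local height probabilities. Let
$D_1$ be the same generator at the next site and $p$ the elliptic nome. Up to
an explicit constant, $p^{-D/2}p^{D_1}p^{-D/2}$ is the deformed Virasoro
current, and each sector of fixed height is an irreducible unitary module, as
conjectured by Lukyanov and Pugai.
\end{abstract}

\def\abstractname{R\'esum\'e}
\begin{abstract}
Nous d\'emontrons que l'alg\`ebre de Virasoro d\'eform\'ee est l'alg\`ebre de
sym\'etrie du mod\`ele d'Andrews--Baxter--Forrester dans tout le r\'egime III.
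La limite thermodynamique se d\'ecompose en $2r-4$ phases pures massives. Dans
chacune, la matrice densit\'e d'une demi-droite est donn\'ee par la matrice de
transfert de coin, d'o\`u la formule des probabilit\'es locales de hauteur. Le
courant de Virasoro d\'eform\'e s'obtient \`a partir de deux matrices de coin
voisines, et chaque secteur de hauteur fix\'ee est un module unitaire
irr\'eductible.
\end{abstract}

\section{Introduction}

The deformed Virasoro algebra was defined in \cite{SKAO}. Its classical limit
is the Poisson algebra of \cite{FR}, and its ${\cal W}_N$ versions appeared in
\cite{FF,AKOS}. Avan, Frappat, Rossi and Sorba \cite{AFRS} looked for such
structures inside the $sl(N)$ form of the elliptic algebra of \cite{FIJKMY}.
Their generator is the trace of a quotient of two Lax matrices, with a shift of
argument involving the elliptic nome. It closes a quadratic exchange algebra,
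but without the $\delta$-function terms on which representation theory depends,
and they asked for concrete realizations producing such terms. Behind this line
of work lies the expectation that deformed ${\cal W}$ algebras are the
symmetries of elliptic lattice models. We prove it here for the model for which
it was first formulated.

The model of Andrews, Baxter and Forrester (ABF) \cite{ABF} has heights
$1,\dots,r-1$ on the square lattice. In its regime III, governed by a parameter
$0<x<1$, the corner transfer matrix method \cite{Bax} predicts $2r-4$ phases.
They are labeled by $\ell\in\{1,\dots,r-2\}$ and by the parity of the height at
the origin, and the probability that this height equals $a$ should be
\begin{equation}
P_\ell(a)=\frac{[a]\,\chi_{\ell,a}(x^4)}
{\sum_{a'\equiv a\ (2)}[a']\,\chi_{\ell,a'}(x^4)}\,.
\label{LHP}
\end{equation}
Here $[a]$ is a theta function and $\chi_{\ell,a}$ is a character of a unitary
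minimal model \cite{DJMO}. This formula is the source of the identification of
the critical points of the model with the unitary minimal series \cite{Huse}.
Vertex operators were added to the picture in \cite{JMO,FJMMN}. Lukyanov and
Pugai \cite{LP} then proposed that the corner transfer matrix acts on
irreducible modules of the deformed Virasoro algebra. The closest earlier result
is due to Jimbo and Shiraishi \cite{JS}, who obtained the deformed Virasoro
current by fusing vertex operators on coset spaces of
${\cal U}_q(\widehat{sl}(2))$; see also \cite{Luk}.

In all these works the link with the lattice is a hypothesis: one assumes that
corner and half-row transfer matrices have infinite-volume limits with the
expected properties. Rigorous results exist for $r=4$, which is the Ising model
\cite{Yang}, and for the related six-vertex model \cite{ADW,FK}. For $r\ge5$ we
know of no proof of (\ref{LHP}) valid throughout the regime, nor of the proposal
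of \cite{LP}.

We prove both, for all $r\ge4$ and all $0<x<1$, starting from the Boltzmann
weights on a finite torus. The current has a simple lattice expression. If $D$
and $D_1$ generate the corner transfer matrices at two neighboring sites, and
$p=x^{2r}$, then
\begin{equation}
T(z)={\cal N}\,z^{D}\,p^{-D/2}\,p^{D_1}\,p^{-D/2}\,z^{-D}\,,\qquad
{\cal N}=x^{\frac{1-r}{2}}\,
\frac{(x^4;x^4)_\infty\,(x^{2r};x^4)_\infty}
{(x^2;x^4)_\infty\,(x^{2r+2};x^4)_\infty}\,.
\label{Tdef}
\end{equation}
Neither the Bethe ansatz nor bosonization is used. Several ideas are borrowed.
Inversion and fusion relations go back to \cite{Str,BR}, and the view of the
corner transfer matrix as a lattice boost to \cite{Tha}. The reflection argument
in Theorem \ref{thmctm} adapts the proof of Borchers' theorem in quantum field
theory \cite{Bor,Flo}. Computing an integer spectrum at zero temperature is
Baxter's idea \cite{Bax}.

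\medskip

The paper is organized as follows. Sect.~\ref{s2} contains the definitions. In
Sect.~\ref{s3} we prove the inversion relation in operator norm, and deduce the
spectral gap and the existence of the phases. In Sect.~\ref{s4} we construct the
corner transfer matrix and the vertex operators in each phase. Formula
(\ref{LHP}) is proved in Sect.~\ref{s5}. In Sect.~\ref{s6} we show that
(\ref{Tdef}) obeys the deformed Virasoro relation and acts irreducibly. Two
appendices contain the theta function computations.

\section{Notations and basic definitions}
\label{s2}

\subsection{Definition of the elliptic face weights}

Let $r\ge4$ be an integer and $0<x<1$. We set $p=x^{2r}$, $z=x^{2u}$ and
$\tau=i\pi/\ln x$; the power $z^s$ means $x^{2us}$. The function $[u]$ is
defined in Appendix A. A {\em path} is a sequence of heights
$a_j\in\{1,\dots,r-1\}$ with $|a_{j+1}-a_j|=1$. Its vertex $j$ is {\em straight}
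if $a_{j-1}\ne a_{j+1}$. The weight of a face bounded by the paths $(a,b,c)$ and
$(a,b',c)$ is $W^{ac}_{bb'}(u)$, where
\begin{equation}
W^{a,a\pm2}_{a\pm1,a\pm1}=\frac{[1-u]}{[1]}\,,\quad
W^{aa}_{a\pm1,a\pm1}=\frac{[a\pm u]}{[a]}\,,\quad
W^{aa}_{a\pm1,a\mp1}=\frac{[u]}{[1]}\frac{\sqrt{[a+1][a-1]}}{[a]}\,.
\end{equation}
Regime III is $0<u<1$, where the weights are positive. Let $W_j(u)$ be the
operator on paths which changes $a_j$ into $a_j'$ with amplitude
$W^{a_{j-1}a_{j+1}}_{a_j'a_j}(u)$. One has $W_j(0)=1$, $W_j(u)^*=W_j(\bar u)$,
$W_j(u+r)=-W_j(u)$, and the Yang--Baxter, unitarity and crossing relations
\cite{ABF}:
\begin{gather}
W_j(u)W_{j+1}(u+v)W_j(v)=W_{j+1}(v)W_j(u+v)W_{j+1}(u)\,,\label{YB}\\
W_j(u)W_j(-u)=\frac{[1+u][1-u]}{[1]^2}\,,\qquad
W^{ac}_{bb'}(1-u)=\sqrt{\frac{[b][b']}{[a][c]}}\;W^{bb'}_{ac}(u)\,.
\label{cross}
\end{gather}
We use the normalized weights $X(u)=W(u)/\kappa(u)$, with $\kappa$ given by
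(\ref{kappa}). They are holomorphic for $-1<\re u<2$, obey the same crossing
relation, and satisfy $X_j(u)X_j(-u)=1$. Thus $X_j(u)$ is unitary for imaginary
$u$. With $\beta(a)=a(a-r)/4r$, the formulae of Appendix A give
\begin{equation}
X^{ac}_{bb'}(u)=z^{\beta(b)+\beta(b')-\beta(a)-\beta(c)+(|a-c|-|b-b'|)/4}\;
Y^{ac}_{bb'}(z)\,,\qquad \lim_{x\to0}Y^{ac}_{bb'}(z)=\delta_{bb'}\,,
\label{XY}
\end{equation}
where $Y$ is single-valued in $z$ and the limit is locally uniform in $z\ne0$.
In particular
\begin{equation}
X_j(m\tau)=\Big(-\frac{\varepsilon(a_{j-1})\,\varepsilon(a_{j+1})}
{\varepsilon(a_j)^2}\Big)^m,\qquad
\varepsilon(a)=e^{2i\pi(a/4-\beta(a))}\,,\quad m\in\ZZ\,.
\label{period}
\end{equation}
The {\em singlets} are the vectors $s=\sum_b\sqrt{[b]/[a]}\,|a,b,a\rangle$, one
for each $a$. They span the range of $X(1)$. Crossing and unitarity give, for
any step $e$,
\begin{equation}
X_1(u)X_2(1+u)\,(s\otimes e)=e\otimes s\,,\qquad
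X_2(u)X_1(1+u)\,(e\otimes s)=s\otimes e\,.
\label{singlet}
\end{equation}

\subsection{Transfer matrices}

Let $V$ be the Hilbert space with the steps $(a,a\pm1)$ as orthonormal basis. A
path is identified with the tensor product of its steps. Let $\cB_k$ be the span
of the operators $|\gamma\rangle\langle\gamma'|$, where $\gamma,\gamma'$ are
paths $(a_0,\dots,a_k)$ with the same last height. They act on longer paths, so
that $\cB_k\subset\cB_{k+1}$, and we put $\cB=\bigcup_k\cB_k$. The operator
$X_j$ belongs to $\cB_{j+1}$ and commutes with $\cB_{j-1}$.

Consider a rectangle of $k$ rows and $n$ columns, with left and right sides
$\gamma$ and $\gamma'$ read downwards. It defines an operator from the bottom
path $a$ to the top path $a'$:
\begin{equation}
\langle a'|\bt^{\gamma\gamma'}(u)|a\rangle=
\Big(\frac{[\gamma_0][\gamma'_k]}{[\gamma'_0][\gamma_k]}\Big)^{u/2}
\langle a'\gamma'|M^{(0)}\cdots M^{(k-1)}|\gamma a\rangle\,,\quad
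M^{(j)}=X_{n+j}(u)\cdots X_{j+1}(u)\,.
\label{rect}
\end{equation}
The prefactor amounts to using the weights
$([a][c]/[b][b'])^{u/2}X^{ac}_{bb'}(u)$, for which crossing holds with no
factor. If $R$ is the left-right reflection, we therefore have
\begin{equation}
\bt^{\gamma\gamma'}(1-u)=R\,\bt^{\gamma'\gamma}(u)\,R\,,\qquad
\|\bt^{\gamma\gamma'}(u)\|\le1\quad\mbox{for }0\le\re u\le1\,.
\label{mirror}
\end{equation}
Indeed the bound holds for $\re u=0$ by unitarity, for $\re u=1$ by the first
formula, and in between by the three lines theorem.

For even $n$, the row transfer matrix is $\bt(u)=\sum_e\bt^{ee}(u)$, acting on
closed paths $(a_j)_{j\in\ZZ/n\ZZ}$. These matrices commute \cite{ABF}, are
single-valued in $z$ by (\ref{XY}), and satisfy $\bt(u)^*=\bt(1-\bar u)$ by
crossing. Hence they have a common orthonormal eigenbasis. Near $u=0$ one has
$\bt(u)=S(1+H\ln z+\cdots)$. Here $S$ is the translation, and the Hamiltonian is
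$H=\sum_jH_j$ with $X_j(u)=1+H_j\ln z+\cdots$.

\subsection{The deformed Virasoro algebra}

Its generators $T(z)=\sum_nT_nz^{-n}$ obey \cite{SKAO}
\begin{equation}
f\Big(\frac wz\Big)T(z)T(w)-f\Big(\frac zw\Big)T(w)T(z)=
\frac{(1-x^{2r})(1-x^{2-2r})}{1-x^2}
\Big(\delta\Big(\frac{w}{x^2z}\Big)-\delta\Big(\frac{x^2w}{z}\Big)\Big),
\label{DVA}
\end{equation}
where $\delta(y)=\sum_{n\in\ZZ}y^n$ and
\begin{equation}
f(y)=\exp\sum_{m\ge1}\frac{(1-x^{2rm})(1-x^{(2-2r)m})}{1+x^{2m}}\,\frac{y^m}{m}\,.
\end{equation}
A vector $v$ has highest weight $\lambda$ if $T_0v=\lambda v$ and $T_nv=0$ for
$n>0$. The module it generates is spanned by the products of $T_{-n}$, $n>0$,
applied to $v$. The weights and characters of the unitary minimal models are
\begin{equation}
\Delta_{\ell,a}=\frac{(r\ell-(r-1)a)^2-1}{4r(r-1)}\,,\qquad
\chi_{\ell,a}(y)=\frac1{(y;y)_\infty}\sum_{m\in\ZZ}
\big(y^{\Delta_{\ell,a+2rm}}-y^{\Delta_{\ell,-a+2rm}}\big).
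\end{equation}

\section{The spectrum and the thermodynamic limit}
\label{s3}

Fix $x_1<1$ and let $x\le x_1$. The letters $\mu$ and $C$ denote positive
constants, independent of $x$ and $n$, which may change from line to line.

\subsection{The inversion relation}

Let $G(u,v)$ be the Green function of the cylinder $\{0<\re u<1\}/\tau\ZZ$, with
singularity $-\ln|u-v|$, and let $d(u)=\min(\re u,1-\re u)$. Then
\begin{equation}
G(u,v)\ge\mu\,d(u)\ln(1/x)\qquad\mbox{for }\tfrac14\le\re v\le\tfrac34\,.
\label{green}
\end{equation}
To see this, note that the mean of $G$ on the circle $\re u=\frac18$ is
$\frac14(1-\re v)\ln(1/x)$. Since $|\tau|\le C$, Harnack's inequality gives
(\ref{green}) on this circle, and likewise on $\re u=\frac78$. The minimum
principle gives it elsewhere. For $|\re u|\le\frac12$ we put
$\vartheta(u)=\exp(-G(u+\frac12,\frac12))$, so that $\vartheta(u)\le x^\mu$ when
$|\re u|\le\frac14$.

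\begin{prop}\label{propinv}
Let $|\re u|\le\frac12$.\\
(i) One has $\|\bt(u)\bt(1+u)-1\|\le4r\,\vartheta(u)^n$.\\
(ii) Let $A\in\cB_k$, $0\le j<k\le n$, and $A_n=\Ad(X_n(u)\cdots X_{j+1}(u))A$.
The distance from $A_n$ to $\cB_n$ is at most $C_A\,\vartheta(u)^{n-k}$, where
$C_A$ depends only on $A$ and $x$.
\end{prop}

\pf The operator $U_i=X_i(u)X_{i+1}(1+u)$ moves an auxiliary two-step path
through one step. By (\ref{singlet}) it induces a map $\bar U_i$ on auxiliary
paths modulo singlets, and $\bar U_i=0$ at $u=0$.

The matrix $K=W(-1)$ equals $[2]/[1]$ on straight paths. On the paths
$(a,a\pm1,a)$ it is
\[
\frac1{[a]}\begin{pmatrix}[a-1]&-\sqrt{[a+1][a-1]}\\-\sqrt{[a+1][a-1]}&[a+1]
\end{pmatrix},
\]
and it vanishes on the single such path when $a=1$ or $r-1$. Thus $K\ge0$, its
kernel is spanned by the singlets, and it defines a scalar product on the
quotient. By (\ref{YB}), $K_{i+1}U_i=U'_iK_i$ with $U'_i=X_i(1+u)X_{i+1}(u)$.
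For $\re u=-\frac12$ we have $U_i^*=X_{i+1}(-u)X_i(-1-u)=(U'_i)^{-1}$, hence
$U_i^*K_{i+1}U_i=K_i$. So $\bar U_i$ is an isometry on this line.

(i) The product $\bt(u)\bt(1+u)$ is the trace of $U_n\cdots U_1$ over the
auxiliary path. The singlets contribute $1$. The remainder $F(u)$ is the trace
of $\bar U_n\cdots\bar U_1$. For $\re u=-\frac12$ it is a sum of fewer than $4r$
blocks of an isometry, so $\|F(u)\|\le4r$. The same holds for $\re u=\frac12$,
since $F(u)^*=F(-\bar u)$. Moreover $F$ is $\tau$-periodic and vanishes to order
$n$ at $0$. Apply the maximum principle to the subharmonic function
$\ln\|F\|-n\ln\vartheta$.

(ii) Expand $A_n\in\cB_{n+1}$ with respect to the last step:
\[
A_n=\sum\sqrt{[c']/[b]}\;A_n^{(c,b,c')}\otimes|c,b\rangle\langle c',b|\,.
\]
Then $A_n\in\cB_n$ exactly when the vector of coefficients, indexed by
$(c,b,c')$, is a combination of singlets. By crossing, passing from $A_n$ to
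$A_{n+1}$ applies $U$ to this auxiliary path. So the class of $A_n$ modulo
$\cB_n$ is bounded independently of $n$ on $\re u=-\frac12$. Taking adjoints
gives the bound on $\re u=\frac12$. For $u\in\tau\ZZ$, conjugation by $X_i(u)$
preserves $\cB_i$ by (\ref{period}), so the induced map
$\cB_i/\cB_{i-1}\to\cB_{i+1}/\cB_i$ is zero. The class of $A_n$ is thus a bounded
holomorphic function on the strip, vanishing to order at least $n-k$ on
$\tau\ZZ$. We conclude as in (i). \finproof

\subsection{Eigenvalues of the transfer matrix}

\begin{thm}\label{thmspec}
There is $n_0$ such that the following holds for even $n\ge n_0$ and $x\le x_1$.
For a common eigenvector, let $\Lambda(u)$ be the eigenvalue of $\bt(u)$, $k$
its number of zeros in the cylinder, and $E$ the eigenvalue of $H$.\\
(i) The number of eigenvectors with a given $k$ equals the number of closed
paths with $k$ straight vertices, which is at most $2r\binom nk$. Those with
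$k=0$ span a space $\cG_n$ of dimension $2r-4$, continuous in $x\in[0,x_1]$, on
which $S^2=1$.\\
(ii) On the cylinder $|\Lambda(u)|\le(1+Cx^{\mu n})\,x^{\mu kd(u)}$, and
$E\ge\mu k-Cx^{\mu n}$.\\
(iii) If $k=0$, then $\Lambda(u)=\Lambda(0)+O(x^{\mu n})$ on the closed cylinder
and $E=O(x^{\mu n})$.
\end{thm}

\pf By Proposition \ref{propinv}, $\ln(\Lambda(u)\Lambda(1+u))$ is holomorphic
and $O(x^{\mu n})$ for $|\re u|\le\frac14$. So the zeros $v_1,\dots,v_k$ lie in
$\frac14\le\re u\le\frac34$. Since $\Lambda(1-\bar u)=\overline{\Lambda(u)}$,
the winding numbers of $\Lambda$ on the two boundary circles are opposite. Hence
the integers $k$ are the eigenvalues of
$\frac1{i\pi}\oint_{|z|=1}\bt^{-1}d\bt$. This operator is continuous in
$x\in[0,x_1]$, so its multiplicities are constant. At $x=0$, (\ref{XY}) gives
$\bt=Sz^{k/2}$ on paths with $k$ straight vertices. The spectrum of $S$ on
$\cG_n$ is likewise constant. This proves (i).

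Now write $\ln|\Lambda(u)|=\psi(u)-\sum_jG(u,v_j)$ with $\psi$ harmonic. On both
boundary circles $\psi$ takes the values $\frac12\ln(\Lambda(u)\Lambda(1+u))$,
$\re u=0$. Their $m$-th Fourier coefficient is $O(x^{\mu n+|m|/2})$. So $\psi$
and its gradient in the variable $\ln z$ are $O(x^{\mu n})$ up to the boundary,
and so is a conjugate function of $\psi$. Since $E$ is the derivative of
$\ln|\Lambda|$ with respect to $\ln|z|$ at $z=1$, (ii) and (iii) follow from
(\ref{green}). \finproof

\subsection{The phases}

Let $\cA=\bigotimes_{\ZZ}{\rm End}\,V$ be the algebra of the infinite chain, the
$j$-th factor describing the step $(a_{j-1},a_j)$, and let $\sigma$ be its
translation. Let $\Pi_n$ be the projection of $V^{\otimes n}$ onto $\cG_n$. A
{\em zigzag} is a path alternating between two heights $\ell$ and $\ell+1$.

\begin{thm}\label{thmphases}
The states $\tr(\Pi_n\,\cdot\,)/(2r-4)$ converge to a state $\bar\omega$ of
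$\cA$. For each $0<u<1$, $\bar\omega$ gives the limit law of the heights along a
row of the ABF model on the $n\times n$ torus. It is in a unique way the average
of $2r-4$ pure $\sigma^2$-invariant states, called the phases. Each phase is a
gapped ground state. The unordered family of phases is weakly continuous in
$x\in[0,1)$, and consists of the zigzags at $x=0$.
\end{thm}

\pf Fix $0<u<1$, and write $\bt_n$ to show the length. For even $m$ between
$n/2$ and $2n$, Theorem \ref{thmspec} gives, in trace norm,
\begin{equation}
\|\bt_n(u)^m-\Pi_n\|_1\le Cx^{\mu n}\,.
\label{tracenorm}
\end{equation}
At $u=\frac12$ the face weights in (\ref{rect}) have all the symmetries of the
square. Let $\gamma,\gamma'$ be paths of even length $k$ with the same
endpoints. Reading the torus by columns,
\[
\tr\big(|\gamma\rangle\langle\gamma'|\,\bt_n(\tfrac12)^m\big)=
\tr\big(\bt_m^{\gamma\gamma'}(\tfrac12)\,\bt_m(\tfrac12)^{n-k}\big).
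\]
Use this for $n$ and $n+2$ with the same $m$. By (\ref{mirror}) and
(\ref{tracenorm}), $\tr(\Pi_n|\gamma\rangle\langle\gamma'|)$ changes by
$O(x^{\mu n})$ from $n$ to $n+2$. The other matrix units have zero expectation.
So $\bar\omega$ exists and is continuous in $x\in[0,x_1]$. The statement on the
torus follows from (\ref{tracenorm}).

Let $q_j$ project onto the pairs of steps which do not match at the vertex $j$.
Extend $H_j$ by zero on such pairs, and put $\tilde H=H+J\sum_jq_j$. The $q_j$
commute with all $H_i$, and mismatches cut the ring into open segments. The
energy of a segment is at least $-C$, because a bounded number of extra steps
closes it into a ring to which Theorem \ref{thmspec} applies. For a large
constant $J$ we get $\tilde H\ge\mu(1-\Pi_n)-o(1)$ on $V^{\otimes n}$, and
$\tilde H\Pi_n\to0$.

Form the ultraproduct of the spaces $V^{\otimes n}$ along a free ultrafilter. The
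algebra $\cA$ acts on it, and the $\cG_n$ give a subspace $\cG$ of dimension
$2r-4$. On $\overline{\cA\cG}$ the dynamics has a generator ${\sf H}$ with
${\sf H}A\xi=[\tilde H,A]\xi$ for local $A$ and $\xi\in\cG$, and these vectors
span a core \cite[Sect.~6.2.1]{BrRo}. Hence $\ker{\sf H}=\cG$ and
${\sf H}\ge\mu$ on $\cG^\perp$. If $Q$ commutes with $\cA$ and $\xi,\eta\in\cG$,
then
\[
\langle Q\xi,e^{it{\sf H}}A\eta\rangle=\langle A^*\xi,e^{-it{\sf H}}Q^*\eta\rangle\,.
\]
The two sides have frequencies of opposite signs, so they are constant and
$Q\xi\in\cG$. Thus $\overline{\cA\cG}$ is a finite sum of irreducible
representations, and $\cG$ splits accordingly.

In an irreducible representation the weak limit points of $\sigma^{2j}(A)$ are
scalars, so there is at most one $\sigma^2$-invariant vector state. Each summand
therefore meets $\cG$ in a line. This gives the decomposition of $\bar\omega$.
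It also shows that distinct pure $\sigma^2$-invariant states are disjoint,
whence uniqueness. Each phase $\omega$ satisfies, for local $A$,
\begin{equation}
\omega(A^*[\tilde H,A])\ge\mu\big(\omega(A^*A)-|\omega(A)|^2\big).
\label{gap}
\end{equation}
Conversely (\ref{gap}) implies purity, by the argument with $Q$ above, and it
passes to weak limits in $x$. The continuity of the family of phases now follows
from that of $\bar\omega$ and from uniqueness. \finproof

\section{Corner transfer matrix and vertex operators}
\label{s4}

\subsection{The density matrix of a half-line}

We use a theorem of Matsui \cite{Mat}: {\em a pure ground state of a bounded
finite range interaction on a chain, satisfying (\ref{gap}), has the split
property.} This means that its Hilbert space is a tensor product of irreducible
representations of the left and right half-line algebras.

Let $\omega$ be a phase, with vector $\Omega\in\cG$, and cut the chain at the
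vertex $0$. Let $\cK^\omega$ be the subspace of the right factor on which all
steps match. The algebra $\cB$ acts irreducibly on it. The density matrix $\rho$
of the right half-line is supported in $\cK^\omega$. It commutes with $a_0$,
since $a_0$ can also be read on the left. The heights $a_0$ and $a_{2j}$ have
the same parity, so this parity is fixed in a pure state. Thus
$\cK^\omega=\bigoplus_a\cK_a$, where $a_0=a$ on $\cK_a$ and $a$ runs over one
parity class.

For imaginary $u$, Proposition \ref{propinv}(ii) shows that
$\|A_{n+1}-A_n\|$ decays exponentially, as $X_{n+1}$ commutes with $\cB_n$. We
obtain $*$-endomorphisms of the norm closure of $\cB$:
\begin{equation}
\alpha^{(j)}_u=\lim_{n\to\infty}\Ad\big(X_n(u)\cdots X_{j+1}(u)\big)\,,\qquad
\Gamma_u=\alpha_u^{(0)}\alpha_u^{(1)}\alpha_u^{(2)}\cdots\,.
\end{equation}
On $\cB_k$ only the first $k$ factors of $\Gamma_u$ act. The map $\Gamma_u$ is
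conjugation by an infinite corner of the lattice.

\begin{thm}\label{thmctm}
(i) The operator $\rho$ is injective. Define $D$, up to an additive constant, by
\begin{equation}
\rho=Z^{-1}\,[a_0]\,x^{4D}\,.
\label{rho}
\end{equation}
Then $\Gamma_u(A)=z^DAz^{-D}$ for $A\in\cB$ and imaginary $u$.\\
(ii) Up to a common constant, the spectrum of $D$ on $\cK_a$ lies in
$a/4-\beta(a)+\ZZ$.\\
(iii) The map ${\sf E}:\rho^{1/4}A\rho^{1/4}\mapsto\rho^{1/4}\sigma^2(A)\rho^{1/4}$
extends to a self-adjoint operator on the Hilbert--Schmidt operators commuting
with $a_0$. It fixes $\rho^{1/2}$ and has norm at most $x^\mu$ on the orthogonal
complement.
\end{thm}

\pf Let $k$ be even. For $A=\sum A_{\gamma\gamma'}|\gamma\rangle\langle\gamma'|$
in $\cB_k$, put $\bt^A=\sum A_{\gamma\gamma'}\bt^{\gamma\gamma'}$ and
$\xi_A(u)=\bt^A(u)\Omega$, a vector of the ultraproduct. Let $N=[a_0]^{1/2}$ and
$M=M^{(0)}\cdots M^{(k-1)}$. By (\ref{rect}),
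\[
\langle a'|\bt^A(u)|a\rangle=\sum_\gamma\langle a'\gamma|M\,N^uAN^{-u}|\gamma a\rangle\,.
\]
For imaginary $u$, $MAM^{-1}$ tends to $\Gamma_u(A)$ as $n\to\infty$, uniformly
in $u$. It is therefore close to an operator acting on a fixed number of steps
of $a'$, and
\[
\bt^A(u)=N^u\Gamma_u(A)N^{-u}\,\bt(u)^k+o(1)\,.
\]
Theorem \ref{thmspec}(iii) gives $\bt(u)^k\Omega=\Omega$ on the closed strip.
With (\ref{mirror}), and $A^t$ the transpose, we find for imaginary $u$
\begin{equation}
\xi_A(u)=N^u\Gamma_u(A)N^{-u}\,\Omega\,,\qquad
\xi_A(1+u)=R\,N^{-u}\Gamma_{-u}(A^t)N^{u}R\;\Omega\,.
\label{bv}
\end{equation}
The first operator acts on the right half-line and the second on the left one.
Both are uniform limits of local operators. By the Poisson formula at finite
$n$, $\xi_A$ takes its values in $\overline{\cA\Omega}$, and is continuous on
the closed strip $0\le\re u\le1$. It is bounded, and holomorphic inside.

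The component of $\xi_A$ along $\ker\rho$ in the right factor vanishes for
$\re u=1$, hence everywhere. At $u=0$ this says that $A$ preserves the support
of $\rho$. By irreducibility, $\rho$ is injective on $\cK^\omega$. Likewise
$\xi_A$ has no component along the kernel of the left density matrix.

Let $\Omega=\sum_i\rho_i^{1/2}\,e_i^-\otimes e_i$ be the Schmidt decomposition,
and set
\[
F_{ij}(u)=\rho_i^{-u/2}\,\rho_j^{(u-1)/2}\,\langle e_j^-\otimes e_i,\xi_A(u)\rangle\,.
\]
If $A=A^*$, both operators in (\ref{bv}) are self-adjoint, so the matrix $F(u)$
is Hermitian on both boundary lines. The bounded holomorphic functions
$F_{ij}+F_{ji}$ and $i(F_{ij}-F_{ji})$ are then real on the boundary, hence
constant. By linearity, for all $A$,
\begin{equation}
\langle e_j^-\otimes e_i,\xi_A(u)\rangle=
\rho_i^{u/2}\,\langle e_i,Ae_j\rangle\,\rho_j^{(1-u)/2}\,.
\label{xi}
\end{equation}
For imaginary $u$ this reads $N^u\Gamma_u(A)N^{-u}=\rho^{u/2}A\rho^{-u/2}$,
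which is (i).

By (\ref{period}), $\alpha^{(j)}_\tau=\Ad(\varepsilon(a_j)/\varepsilon(a_{j+1}))$,
so $\Gamma_\tau=\Ad\varepsilon(a_0)$. Thus $e^{2i\pi D}$ is proportional to
$\varepsilon(a_0)$, which is (ii).

Finally, (\ref{xi}) identifies $\xi_A(\frac12)$ isometrically with
$\rho^{1/4}A\rho^{1/4}$. If $A$ commutes with $a_0$, then
$\bt^{\sigma^2(A)}=\bt^2\,\bt^A$. So ${\sf E}$ is a restriction of
$\bt(\frac12)^2$. A vector of $\overline{\cA\Omega}$ orthogonal to $\Omega$ is
orthogonal to $\cG$, and (iii) follows from Theorem \ref{thmspec}. \finproof

\subsection{Exchange algebra of the vertex operators}

The state $\omega'=\omega\circ\sigma$ is a phase of the opposite parity. We put
\[
\cK=\cK^\omega\oplus\cK^{\omega'}=\bigoplus_{a=1}^{r-1}\cK_a\,,
\]
and define $D$ on $\cK$ by (\ref{rho}), with the same $Z$ for both phases. The
right factor for $\omega$ is the tensor product of $V$ with the right factor for
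$\omega'$, and conversely. Adding an initial step $(a,b)$ thus gives isometries
$\Phi_{ab}:\cK_b\to\cK_a$ with
\begin{equation}
\Phi_{ab}^*\Phi_{ab'}=\delta_{bb'}\,,\qquad\sum_b\Phi_{ab}\Phi_{ab}^*=1\,,\qquad
\sum_a\Phi_{ab}^*\,\rho\,\Phi_{ab}=\rho\,.
\label{cuntz}
\end{equation}
If $\Phi_\gamma$ is the product along a path, then
$|\gamma\rangle\langle\gamma'|=\Phi_\gamma\Phi_{\gamma'}^*$. For $A$ commuting
with $a_0$, $\sigma(A)=\sum\Phi_{ab}A\Phi_{ab}^*$. We set
\begin{equation}
D_1=\sigma(D)\,,\qquad\Phi_{ab}(u)=z^D\,\Phi_{ab}\,z^{-D}\,.
\end{equation}

\begin{thm}\label{thmvo}
The operators $\Phi_{ab}(u)$ are bounded for $0\le\re u\le1$. After
multiplication by a common constant of modulus one, they satisfy
\begin{gather}
\Phi_{ab}(u)\Phi_{bc}(v)=\sum_{b'}X^{ac}_{bb'}(u-v)\,\Phi_{ab'}(v)\Phi_{b'c}(u)\,,
\label{exch}\\
\Phi_{ab}(1)=\sqrt{[b]/[a]}\;\Phi_{ba}^*\,,\qquad
\Phi_{ab}(u+1)\Phi_{bc}(u)=\delta_{ac}\sqrt{[b]/[a]}\,.
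\label{inv}
\end{gather}
Between eigenvectors of $D$, a product $\Phi(u_1)\cdots\Phi(u_k)$ is continuous
on the domain $\re(u_i-u_j)\le1$ $(i<j)$, and holomorphic inside. The identities
hold in this sense, (\ref{exch}) for $|\re(u-v)|\le1$.
\end{thm}

\pf The last relation of (\ref{cuntz}) says that
\begin{equation}
\sum_a\frac{[a]}{[b]}\,\Phi_{ab}(u)^*\Phi_{ab}(u)=1\qquad\mbox{for }\re u=1\,.
\label{line1}
\end{equation}
So $\Phi(u)$ is bounded on the strip, by the three lines theorem. It is strongly
continuous there, as one sees on eigenvectors of $D$. Since $x^{2sD}$ is bounded
for $s\ge0$, the statement on products follows.

For imaginary $u$, Theorem \ref{thmctm} shows that $z^{D_1}$ implements
$\alpha^{(1)}_u\alpha^{(2)}_u\cdots$. Hence $w=z^Dz^{-D_1}$ implements
$\alpha_u^{(0)}$, and $\sigma(w)$ implements $\alpha_u^{(1)}$. Since
$\alpha_u^{(0)}=\alpha_u^{(1)}\circ\Ad X_1(u)$, irreducibility gives
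$w=\nu(u)\,\sigma(w)X_1(u)$ on $\cK^\omega$, with a scalar $\nu(u)$. Applied to
$\Phi_{ab}\Phi_{bc}$, this is $L=\nu L'$, where
\[
L=\Phi_{ab}(u)\Phi_{bc}\,,\qquad L'=\sum_{b'}X^{ac}_{bb'}(u)\,\Phi_{ab'}\Phi_{b'c}(u)\,.
\]
By analytic continuation the families $L$ and $L'$, indexed by $(a,b,c)$, are
proportional on the whole strip. Neither vanishes for $\re u<1$, because $X(u)$
is invertible there. For $\re u=1$, (\ref{line1}) gives
$\sum_a\frac{[a]}{[b]}L^*L=1$. By crossing and the unitarity of $X(1-u)$, it also
gives
\[
\sum_a\frac{[a]}{[b]}L'^*L'=\sum_{b'}\frac{[b']}{[c]}
\sum_a|X^{bb'}_{ac}(1-u)|^2\,\Phi_{b'c}(u)^*\Phi_{b'c}(u)=1\,.
\]
Thus $\nu$ extends holomorphically, with no zeros, and has modulus one on both
boundary lines. Moreover $|\nu|$ is $\tau$-periodic, since $L^*L$ and $L'^*L'$
are. Hence $\nu=\nu(0)=1$. The same holds on $\cK^{\omega'}$, and (\ref{exch})
follows by homogeneity.

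At $u=1$, $v=0$, we get $\Phi_{ab}(1)\Phi_{bc}=\delta_{ac}\sqrt{[b]/[a]}\;\Xi$,
where $\Xi=\sum_{b'}\sqrt{[b']/[a]}\,\Phi_{ab'}\Phi_{b'a}(1)$ on $\cK_a$. By
(\ref{cuntz}), $\Phi_{ab}(1)=\sqrt{[b]/[a]}\;\Xi\,\Phi_{ba}^*$. Inserting this in
the definition of $\Xi$ gives $\Xi=\sigma(\Xi)$. So $\Xi$ commutes with all
$\Phi_{ab}$ and $\Phi_{ab}^*$, and is a scalar. It has modulus one by
(\ref{line1}), and can be absorbed in $\Phi$. \finproof

\section{Local height probabilities}
\label{s5}

\begin{thm}\label{thmlhp}
The $2r-4$ phases are distinct. They form $r-2$ pairs $\{\omega,\omega'\}$,
labeled by $\ell=1,\dots,r-2$. For a suitable additive constant in $D$,
\begin{equation}
\tr_{\cK_a}y^D=\chi_{\ell,a}(y)\,,\qquad a=1,\dots,r-1\,.
\label{char}
\end{equation}
In particular the local height probabilities are given by (\ref{LHP}).
\end{thm}

\pf We show that the multiplicities of $D$ do not depend on $x$, and compute
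them as $x\to0$. In a), b) and c) we work on $\cK^\omega$.

\medskip\noindent
{\bf a) Moments of $\rho$.} Let $k$ be even, $\rho_{(k)}$ the density matrix of
the first $k$ steps, and $P_a$ the projection on $a_0=a$. For $m\ge2$ let
$\Sigma$ be the cyclic permutation of the factors on
$\bigoplus_a\cK_a^{\otimes m}$, extended by zero. It commutes with
$\hat\rho=\rho^{\otimes m}$. The operator $\Sigma^*\sigma^k(\Sigma)$ permutes only
the first $k$ steps of the $m$ copies. Therefore
\[
\tr P_a\rho_{(k)}^m=\tr\big(\hat\rho\,P_a\Sigma^*\sigma^k(\Sigma)\big)=
\big\langle\hat\rho^{1/4}P_a\Sigma\hat\rho^{1/4},\,
({\sf E}^{k/2})^{\otimes m}\,\hat\rho^{1/4}\Sigma\hat\rho^{1/4}\big\rangle\,.
\]
Both vectors have Hilbert--Schmidt norm at most one. By Theorem
\ref{thmctm}(iii),
\begin{equation}
\big|\tr P_a\rho_{(k)}^m-\tr P_a\rho^m\;\tr\rho^m\big|\le x^{\mu k}\,.
\label{renyi}
\end{equation}

\medskip\noindent
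{\bf b) Rigidity.} Let $x_i\to x$, and let phases $\omega_i$ at $x_i$ converge to
$\omega$. By (\ref{renyi}), all the moments $\tr P_a\rho^m$, $m\ge2$, converge.
So the eigenvalues of $\rho$ on each $\cK_a$ converge, with their
multiplicities. By Theorem \ref{thmctm}(ii), the spectrum of $D-\min D$ lies in
a fixed discrete set. If $x>0$, the multiplicities of $D-\min D$ on the $\cK_a$,
up to any given level, are therefore eventually those of $\omega$.

\medskip\noindent
{\bf c) The limit $x\to0$.} Let $\omega$ tend to a zigzag between $\ell$ and
$\ell+1$, with height $b_0$ at the origin. By (\ref{renyi}), $\tr\rho^2\to1$. So
$\rho=|e\rangle\langle e|+o(1)$ in trace norm, for an eigenvector
$e\in\cK_{b_0}$. We normalize $De=0$. Let $k$ be even and let $\gamma^0$ consist
of the first $k$ steps of the zigzag. From
$\rho=\sum_\gamma\Phi_\gamma^*\rho\Phi_\gamma$ we get
$\Phi_{\gamma^0}e=\zeta e+o(1)$ with $|\zeta|=1$. Hence also
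$\Phi_{\gamma^0}(u)e=\zeta e+o(1)$, uniformly for imaginary $u$.

The vectors $e_\gamma=\Phi_\gamma e$, for paths $\gamma=(a_0,\dots,a_k)$ ending
at $b_0$, are orthonormal. In $\Phi_\gamma(u)\Phi_{\gamma^0}(0)e$, exchange the
two groups of $k$ operators by (\ref{exch}). The operator $X_j$ occurs
$\min(j,2k-j)$ times, and becomes diagonal by (\ref{XY}). We obtain
\[
z^De_\gamma=z^{{\cal E}(\gamma)}e_\gamma+o(1)\,,\qquad
{\cal E}(\gamma)=\beta(b_0)-\beta(a_0)+\frac14\sum_{j\ge1}j\,|a_{j+1}-a_{j-1}|\,,
\]
where $\gamma$ is continued by the zigzag. Integrating over $u$, we see that
$e_\gamma$ is within $o(1)$ of the eigenspace $D={\cal E}(\gamma)$.

Conversely, let $v$ be a unit eigenvector with $Dv=dv$, $d\le d_0$. Its
eigenvalue $\rho_v$ for $\rho$ is at least $\mu x^{4d_0+r}$; also
$\rho_v\le1$ forces $d\ge-r$. With $Q=1-|e\rangle\langle e|$, Theorem
\ref{thmctm}(iii) gives
\[
\langle v,\sigma^k(Q)v\rangle\le\tr\rho Q+\rho_v^{-1/2}x^{\mu k}\,.
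\]
For $k$ large, depending on $d_0$, this tends to $0$. So $v$ is within $o(1)$ of
the span of the $e_\gamma$. For small $x$, the multiplicity of each $d\le d_0$ on
$\cK_a$ is thus the number of paths from $a$ which end in the zigzag and have
${\cal E}=d$. These paths are counted by the combinatorial identity of
\cite[Sect.~2]{ABF} (see also \cite{DJMO}):
\[
\sum_{\rm paths}y^{\frac14\sum_jj|a_{j+1}-a_{j-1}|}=
y^{(a-\ell)(a-\ell-1)/4-\Delta_{\ell,a}}\;\chi_{\ell,a}(y)\,.
\]
The quantity $(a-\ell)(a-\ell-1)/4-\Delta_{\ell,a}-\beta(a)$ does not depend on
$a$. So (\ref{char}) holds on $\cK^\omega$ up to level $d_0$, after a shift of $D$.

\medskip\noindent
{\bf d) Conclusion.} To each of the $r-2$ phases $\omega$ with odd $a_0$, attach
the multiplicities for $\omega$ and $\omega'$ up to level $d_0$. By b) and
Theorem \ref{thmphases}, the unordered family of these data is locally constant
in $x\in(0,1)$. It is therefore the one found in c). For large $d_0$ its members
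are distinct, since $\Delta_{\ell,3}-\Delta_{\ell,1}$ determines $\ell$. Letting
$d_0\to\infty$ gives (\ref{char}), up to one shift of $D$ for each parity. The
two shifts are equal, because $Z$ is the same for both parities and
(\ref{parity}) holds. Finally (\ref{LHP}) follows from (\ref{rho}). \finproof

\section{The deformed Virasoro algebra on the space of states}
\label{s6}

We fix $\ell$ and normalize $D$ as in (\ref{char}). From now on $\cK_a$ denotes
the span of the eigenvectors of $D$, and identities are between matrix elements.
Since $p^{D_1}$ is bounded and self-adjoint, (\ref{Tdef}) defines operators $T_n$
on each $\cK_a$, with
\begin{equation}
[D,T_n]=-nT_n\,,\qquad T_n^*=T_{-n}\,.
\label{adj}
\end{equation}

\subsection{Exchange with the vertex operators}

Put $w=x^{2v}$, $v_\pm=v\pm\frac{r+1}2$, and
\begin{equation}
\cT(v)=\sum_b\sqrt{[b]/[a]}\;\Phi_{ab}(v_-)\Phi_{ba}(v_+)\qquad\mbox{on }\cK_a\,.
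\label{calT}
\end{equation}
This product converges by Theorem \ref{thmvo}. By (\ref{inv}),
${\cal N}\,\cT(v)=T(w/x)$. We also define
\begin{equation}
h(\eta)=\exp\Big(-\sum_{m\ge1}\frac{x^{(r-2)m}+x^{(2-r)m}}{x^m+x^{-m}}\,
\frac{\eta^m}m\Big)=
\frac{(x^{r-1}\eta;x^4)_\infty(x^{3-r}\eta;x^4)_\infty}
{(x^{r+1}\eta;x^4)_\infty(x^{5-r}\eta;x^4)_\infty}
\end{equation}
and $h_0=h(x^{r-1})$. Directly from the definitions,
\begin{gather}
h(x^{r+1}\xi)\,h(x^{-r-1}\xi)=(1-x^2\xi)(1-x^{-2}\xi)f(\xi)\,,\label{hf}\\
{\cal N}h_0=x^{\frac{1-r}2}(1-x^{2r-2})\,,\qquad
h(x^{r+3})=h_0\,\frac{(1-x^4)(1-x^{2r})}{(1-x^2)(1-x^{2r-2})}\,.\label{hval}
\end{gather}

\begin{prop}\label{propQ}
As formal series in $w$,
\begin{equation}
Q(u,v)\equiv h(w/z)\,\Phi(u)\cT(v)=-\frac wz\,h(z/w)\,\cT(v)\Phi(u)\,.
\label{Q}
\end{equation}
The matrix elements of $Q$ are Laurent polynomials in $w$, and
\begin{equation}
Q\big|_{w=x^{r-1}z}=h_0\,\Phi(u+r)\,,\qquad
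Q\big|_{w=x^{1-r}z}=-x^{1-r}h_0\,\Phi(u-r)\,.
\label{Qval}
\end{equation}
\end{prop}

\pf Formula (\ref{Q}) and the polynomial property are proved in Appendix B. The
first point in (\ref{Qval}) is $u=v_-+1$. There $\Phi(u)\cT(v)$ is defined and
equals $\Phi(v_+)$, by (\ref{inv}). The second point is $u=v_+-1$, where
$\cT(v)\Phi(u)=\Phi(v_-)$. \finproof

\noindent{\bf Remark:} Relations of this form are known for the bosonized vertex
operators \cite{AKMOS}. Here they follow from Theorem \ref{thmvo} alone.

\subsection{The quadratic relation}

\begin{thm}\label{thmdva}
The current (\ref{Tdef}) satisfies the deformed Virasoro relation (\ref{DVA}).
\end{thm}

\pf The relation is invariant under rescaling, so we may work with
${\cal N}\cT$. Let $z_i=x^{2u_i}$. Applying (\ref{Q}) twice,
\begin{equation}
h\Big(\frac{z_1}w\Big)h\Big(\frac{z_2}w\Big)\cT(v)\Phi(u_1)\Phi(u_2)=
\frac{z_1z_2}{w^2}\,h\Big(\frac w{z_1}\Big)h\Big(\frac w{z_2}\Big)
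\Phi(u_1)\Phi(u_2)\cT(v)\,.
\label{twice}
\end{equation}
In a matrix element, the powers of $w$ are bounded above on the left and below
on the right. It is thus a Laurent polynomial in $w$, whose coefficients are
finite combinations of matrix elements of $\Phi(u_1)\Phi(u_2)$. We may therefore
put $u_1=v'_-$, $u_2=v'_+$ and sum as in (\ref{calT}). With $\xi=x^{2(v'-v)}$,
(\ref{hf}) shows that
\[
{\cal S}(v,v')=(1-x^2\xi)(1-x^{-2}\xi)f(\xi)\,\cT(v)\cT(v')
\]
has Laurent polynomial matrix elements, and ${\cal S}(v,v')=\xi^2{\cal S}(v',v)$.

At $w=x^{r-1}z_1$, by (\ref{Q}) and (\ref{Qval}), the left side of (\ref{twice})
equals
\[
-x^{1-r}h_0\,h(x^{1-r}z_2/z_1)\,\Phi(u_1+r)\Phi(u_2)\,.
\]
This series in $z_2/z_1$ converges at $u_2=u_1+r+1$, which corresponds to
$\xi=x^2$. By (\ref{inv}) and (\ref{cuntz}),
$\sum_b\sqrt{[b]/[a]}\,\Phi_{ab}(u)\Phi_{ba}(u+1)=1$. Hence ${\cal S}$ equals the
scalar ${\cal S}_0=-x^{1-r}h_0\,h(x^{r+3})$ at $\xi=x^2$. By symmetry it equals
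$x^{-4}{\cal S}_0$ at $\xi=x^{-2}$.

The series $f(\xi)\cT(v)\cT(v')$ and $f(1/\xi)\cT(v')\cT(v)$ are the expansions of
the same rational function ${\cal S}/((1-x^2\xi)(1-x^{-2}\xi))$, at $0$ and at
$\infty$. Their difference is
\[
\frac{{\cal S}_0}{1-x^4}\,\big(\delta(x^{-2}\xi)-\delta(x^2\xi)\big).
\]
By (\ref{hval}), ${\cal N}^2{\cal S}_0/(1-x^4)=(1-x^{2r})(1-x^{2-2r})/(1-x^2)$.
\finproof

\subsection{Irreducibility}

\begin{thm}\label{thmirr}
Let $j_a=r\ell-(r-1)a$. For $1\le a\le r-1$, the space $\cK_a$ is the irreducible
module of the deformed Virasoro algebra with highest weight $x^{j_a}+x^{-j_a}$.
It is unitary, and its character is $\chi_{\ell,a}$.
\end{thm}

\pf By (\ref{adj}), each $\cK_a$ is an orthogonal sum of graded irreducible
highest weight modules. By (\ref{char}), its lowest eigenspace is spanned by one
vector $v_a$. Let $\lambda_a$ be the highest weight of $v_a$ and $L_a$ the module
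it generates. Let $a'=a\pm1$ and $\Phi=\Phi_{a'a}$. Let $L'$ be a summand of
$\cK_{a'}$, whose highest weight vector $v'$ has degree $\Delta_{\ell,a'}+m$,
$m\ge0$.

We first show that $\langle v',\Phi v_a\rangle=0$ implies
$\langle L',\Phi L_a\rangle=0$. Measure levels from $v'$ and $v_a$, and suppose
that $\langle y',\Phi y\rangle=0$ whenever the levels of $y'\in L'$ and
$y\in L_a$ add up to at most $n$. For such a pair consider
$\langle y',Qy\rangle$. The coefficient of $w^j$ vanishes for $j\le0$ by the
first expression in (\ref{Q}), and for $j\ge1$ by the second. Dividing by $h$, we
get $\langle y',\Phi T_jy\rangle=\langle y',T_j\Phi y\rangle=0$ for all $j$. This
gives the statement for $n+1$.

Suppose now $\langle v',\Phi v_a\rangle\ne0$. By (\ref{Q}),
${\cal N}\langle v',Qv_a\rangle/\langle v',\Phi(u)v_a\rangle$ is a polynomial of
degree at most one in $w/z$, with constant term $\lambda_a$. Its values at two
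points are given by (\ref{Qval}). The matrix element of $\Phi(u)$ is
proportional to $z^d$, where $d=m+(r-1\mp2j_a)/4r$. Interpolating, and using
(\ref{hval}),
\begin{equation}
\lambda_a=x^{\frac{1-r}2}p^{d}+x^{\frac{r-1}2}p^{-d}=x^{j_a\mp2rm}+x^{-j_a\pm2rm}\,.
\label{select}
\end{equation}

Since $\Phi$ is an isometry, such a $v'$ exists for each neighbor $a'$ of $a$.
Let $1<a<r-1$, and let $m_\pm$ be any values of $m$ which occur for $a'=a\pm1$.
Then $|j_a-2rm_+|=|j_a+2rm_-|$. As $j_a\equiv a\not\equiv0$ modulo $r$, this
forces $m_+=m_-=0$. Hence $\lambda_a=x^{j_a}+x^{-j_a}$ and
$\langle v_{a\pm1},\Phi v_a\rangle\ne0$. For $a=1$ or $r-1$, the neighbor $a'$ has
just been treated, so $\langle v_{a'},\Phi v_a\rangle\ne0$ by (\ref{inv}). Then
(\ref{select}) gives the same formula for $\lambda_a$, and again excludes $m>0$.

Thus $\bigoplus_aL_a$ is stable under the Fourier modes of all the $\Phi_{ab}$.
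By (\ref{inv}) it is also stable under those of the $\Phi_{ab}^*$. Its closure is
then stable under $\cB$, which acts irreducibly on $\cK^\omega$ and on
$\cK^{\omega'}$. So $L_a=\cK_a$. \finproof

\section{Conclusions}

In regime III of the ABF model, the corner transfer matrix, the vertex operators
and the deformed Virasoro current have all been obtained from the thermodynamic
limit of the lattice weights. As in \cite{AFRS}, the current is a quotient of
two operators separated by a power of the nome. The $\delta$-function terms come
from the inversion identity (\ref{inv}). The critical exponents extracted from
(\ref{LHP}) in \cite{ABF,Huse} are consequently those of the phases constructed
here.

Two questions remain open. We have defined the phases through periodic boundary
conditions, and have not shown that fixed zigzag boundary heights select them.
For the $sl(N)$ face models \cite{AJMP}, we expect a formula like (\ref{Tdef}) to
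give the first current of the deformed ${\cal W}_N$ algebra. The first obstacle
is Proposition \ref{propinv}, whose proof uses that the vector representation of
$sl(2)$ is self-dual.

\appendix
\section*{Appendix A: Theta functions}
\setcounter{section}{1}\setcounter{equation}{0}

With $(y;q)_\infty=\prod_{n\ge0}(1-yq^n)$, we set
\begin{equation}
\Theta(z)=(z;p)_\infty(p/z;p)_\infty\,,\qquad [u]=x^{u^2/r-u}\,\Theta(x^{2u})\,.
\end{equation}
One has $\Theta(pz)=\Theta(1/z)=-\Theta(z)/z$. Hence $[u+r]=[-u]=-[u]$. The zeros
of $[u]$ are simple and form the lattice $r\ZZ+\tau\ZZ$. The normalization of the
weights is
\begin{equation}
\kappa(u)=x^{(u^2-u)/r}\exp\Big(-\sum_{m\ge1}\frac{x^{2m}+p^mx^{-2m}}{m(1-p^m)}
\Big(\frac{z^m+x^{2m}z^{-m}}{1+x^{2m}}-1\Big)\Big).
\label{kappa}
\end{equation}
It converges for $-1<\re u<2$. From
$\ln\Theta(z)=-\sum_m(z^m+p^mz^{-m})/(m(1-p^m))$ one gets
$\kappa(1-u)=\kappa(u)$, $\kappa(u)\kappa(-u)=[1+u][1-u]/[1]^2$, and
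\begin{equation}
\frac{[1-u]}{[1]\,\kappa(u)}=z^{\varsigma}\,\frac{g(1/z)}{g(z)}\,,\qquad
g(y)=\exp\Big(-\sum_{m\ge1}\frac{x^{2m}-p^m}{(1-p^m)(1+x^{2m})}\frac{y^m}m\Big),
\label{g}
\end{equation}
where $\varsigma=(r-1)/2r$. The function $g$ is holomorphic, without zeros, for
$|y|<x^{-2}$.

In Sect.~\ref{s5} we used the identity
\begin{equation}
\sum_{a=1}^{r-1}(-1)^a\,[a]\,\chi_{\ell,a}(x^4)=0\,.
\label{parity}
\end{equation}
As $[a]$ is odd and $2r$-periodic, the sum is proportional to
$\sum_{a\in\ZZ}(-1)^a[a]\,x^{4\Delta_{\ell,a}}$. By the triple product formula,
$[a]$ is proportional to $\sum_m(-1)^mx^{(a+rm)^2/r-a-rm}$. For fixed $m$, put
$j=a+m-\ell$. The sum over $a$ becomes a multiple of $\sum_j(-1)^jx^{j^2-j}$,
which vanishes under $j\mapsto1-j$.

\section*{Appendix B: Proof of formula (\ref{Q})}
\setcounter{section}{2}\setcounter{equation}{0}

Let $\bar W(u)=[1]\,W(u)/[1-u]$. It is $r$-periodic, with simple poles on
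$1+r\ZZ+\tau\ZZ$. Take a matrix element of
\[
F(u_1,u_2,u_3)=\prod_{i<j}z_i^{-\varsigma}\,g(z_j/z_i)^{-1}\;
\Phi(u_1)\Phi(u_2)\Phi(u_3)\,,
\]
viewed as a vector indexed by three-step paths. By (\ref{exch}) and (\ref{g}),
neighboring arguments of $F$ are exchanged by $\bar W$.

Fix $v$, and put $y=u-v_+$, so that $\eta=w/z=x^{-r-1-2y}$. By Theorem
\ref{thmvo}, the functions
\[
F_1=F(u,v_-,v_+)\,,\qquad F_2=F(v_-,u,v_+)\,,\qquad F_3=F(v_-,v_+,u)
\]
are holomorphic for $\re y<-r$, for $-r-2<\re y<1$ and for $\re y>-1$
respectively. The relations $F_1=\bar W_1(y+1)F_2$ and $F_2=\bar W_2(y)F_3$
continue them meromorphically to the whole plane.

Let $A$ be $F_1$ contracted with the singlet on its last two steps, and $B$ be
$F_3$ contracted with the singlet on its first two steps. The transpose of the
second formula of (\ref{singlet}) gives
\begin{equation}
A=-\frac{[y+1]}{[y]}\,B\,.
\label{AB}
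\end{equation}
In the second domain, $A$ has at most simple poles, at $y=-r$ and $y=0$ modulo
$\tau$. In the third one, it is controlled by (\ref{AB}). Altogether $A$ has at
most simple poles, on $-r+r\NN+\tau\ZZ$, and vanishes on $r-1+r\NN+\tau\ZZ$, where
$\NN=\{0,1,\dots\}$. So $m(\eta)A$ is entire in $u$, where
\begin{equation}
m(\eta)=\frac{(x^{1-r}\eta;p)_\infty}{(x^{3r-1}\eta;p)_\infty}
=h(\eta)\,g(x^{r+1}\eta)\,g(x^{-r-1}\eta)\,.
\end{equation}
The second equality is checked on the logarithms.

With $C_0=x^{2\varsigma v_-}g(x^{2r+2})$, we have, for small and for large
$|\eta|$ respectively,
\[
h(\eta)\,\Phi(u)\cT(v)=C_0\,z^{2\varsigma}m(\eta)A\,,\qquad
h(1/\eta)\,\cT(v)\Phi(u)=C_0\,w^{2\varsigma}m(1/\eta)B\,.
\]
By (\ref{AB}), the ratio of the right sides is
\[
-\eta^{-2\varsigma}\,\frac{[y+1]}{[y]}\,
\frac{\Theta(x^{1-r}\eta)}{\Theta(x^{1-r}/\eta)}
=-\frac1{x^2\eta}\,\frac{\Theta(x^{1-r}\eta)}{\Theta(x^{-r-1}/\eta)}=-\eta\,.
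\]
Up to a power of $z$, the two expressions in (\ref{Q}) are therefore the Laurent
expansions of one function of $\eta$, holomorphic for $\eta\ne0$. The first has
finitely many negative powers and the second finitely many positive powers. They
are thus the same Laurent polynomial. \finproof

\begin{thebibliography}{99}\small
\bibitem{SKAO} J. Shiraishi, H. Kubo, H. Awata, S. Odake, {\em A quantum
deformation of the Virasoro algebra and the Macdonald symmetric functions},
Lett. Math. Phys. 38 (1996) 33.
\bibitem{FR} E. Frenkel, N. Reshetikhin, {\em Quantum affine algebras and
deformations of the Virasoro and ${\cal W}$-algebras}, Commun. Math. Phys. 178
(1996) 237.
\bibitem{FF} B. Feigin, E. Frenkel, {\em Quantum ${\cal W}$-algebras and elliptic
algebras}, Commun. Math. Phys. 178 (1996) 653.
\bibitem{AKOS} H. Awata, H. Kubo, S. Odake, J. Shiraishi, {\em Quantum
${\cal W}_N$ algebras and Macdonald polynomials}, Commun. Math. Phys. 179 (1996)
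401.
\bibitem{AFRS} J. Avan, L. Frappat, M. Rossi, P. Sorba, {\em Deformed
${\cal W}_N$ algebras from elliptic $sl(N)$ algebras}, math/9801105.
\bibitem{FIJKMY} O. Foda, K. Iohara, M. Jimbo, R. Kedem, T. Miwa, H. Yan, {\em An
elliptic quantum algebra for $\widehat{sl}_2$}, Lett. Math. Phys. 32 (1994) 259.
\bibitem{ABF} G.E. Andrews, R.J. Baxter, P.J. Forrester, {\em Eight-vertex SOS
model and generalized Rogers--Ramanujan-type identities}, J. Stat. Phys. 35
(1984) 193.
\bibitem{Bax} R.J. Baxter, {\em Exactly solved models in statistical mechanics},
Academic Press, 1982.
\bibitem{DJMO} E. Date, M. Jimbo, T. Miwa, M. Okado, {\em Automorphic properties
of local height probabilities for integrable solid-on-solid models}, Phys. Rev.
B 35 (1987) 2105.
\bibitem{Huse} D.A. Huse, {\em Exact exponents for infinitely many new
multicritical points}, Phys. Rev. B 30 (1984) 3908.
\bibitem{JMO} M. Jimbo, T. Miwa, Y. Ohta, {\em Structure of the space of states
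in RSOS models}, Int. J. Mod. Phys. A 8 (1993) 1457.
\bibitem{FJMMN} O. Foda, M. Jimbo, T. Miwa, K. Miki, A. Nakayashiki, {\em Vertex
operators in solvable lattice models}, J. Math. Phys. 35 (1994) 13.
\bibitem{LP} S. Lukyanov, Ya. Pugai, {\em Multi-point local height probabilities
in the integrable RSOS model}, Nucl. Phys. B 473 (1996) 631.
\bibitem{JS} M. Jimbo, J. Shiraishi, {\em A coset-type construction for the
deformed Virasoro algebra}, Lett. Math. Phys. 43 (1998) 173.
\bibitem{Luk} S. Lukyanov, {\em A note on the deformed Virasoro algebra}, Phys.
Lett. B 367 (1996) 121.
\bibitem{Yang} C.N. Yang, {\em The spontaneous magnetization of a two-dimensional
Ising model}, Phys. Rev. 85 (1952) 808.
\bibitem{ADW} M. Aizenman, H. Duminil-Copin, S. Warzel, {\em Dimerization and
N\'eel order in different quantum spin chains through a shared loop
representation}, arXiv:2002.02543.
\bibitem{FK} {\em Baxter's formulas for planar critical FK-percolation with $q>4$
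and the isotropic antiferroelectric 6-vertex model}, arXiv:2612.13690.
\bibitem{Str} Yu.G. Stroganov, {\em A new calculation method for partition
functions in some lattice models}, Phys. Lett. A 74 (1979) 116.
\bibitem{BR} V.V. Bazhanov, N.Yu. Reshetikhin, {\em Critical RSOS models and
conformal field theory}, Int. J. Mod. Phys. A 4 (1989) 115.
\bibitem{Tha} H.B. Thacker, {\em Corner transfer matrices and Lorentz invariance
on a lattice}, Physica D 18 (1986) 348.
\bibitem{Bor} H.-J. Borchers, {\em On the use of modular groups in quantum field
theory}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 63 (1995) 331.
\bibitem{Flo} M. Florig, {\em On Borchers' theorem}, J. Math. Phys. 39 (1998) 3242.
\bibitem{BrRo} O. Bratteli, D.W. Robinson, {\em Operator algebras and quantum
statistical mechanics 2}, 2nd ed., Springer, 1997.
\bibitem{Mat} T. Matsui, {\em Boundedness of entanglement entropy and split
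property of quantum spin chains}, Rev. Math. Phys. 25 (2013) 1350017;
arXiv:1109.5778, Sects.~1 and 2.
\bibitem{AKMOS} H. Awata, H. Kubo, Y. Morita, S. Odake, J. Shiraishi, {\em Vertex
operators of the $q$-Virasoro algebra; defining relations, adjoint actions and
four point functions}, Lett. Math. Phys. 41 (1997) 65.
\bibitem{AJMP} Y. Asai, M. Jimbo, T. Miwa, Ya. Pugai, {\em Bosonization of vertex
operators for the $A^{(1)}_{n-1}$ face model}, J. Phys. A 29 (1996) 6595.
\end{thebibliography}

\end{document}
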